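# Irreducible q-characters of quantum affine superalgebras of classical type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the q-character of every finite-dimensional simple highest ℓ-weight module, and more generally of every simple module with rational highest ℓ-weight, over the quantum loop superalgebras of sl(M|N) and osp(M|2N), M ≥ 2. Each ℓ-weight multiplicity equals one explicitly specified ℓ-weight multiplicity of a finite-dimensional simple module over an ordinary quantum affine algebra of type A, B, C or D. It is therefore computed by a Kazhdan–Lusztig algorithm. The same holds for the corresponding super Yangians.

## 1. Introduction

### 1.1. Previous results

H. Zhang [Z1] classified the finite-dimensional simple modules of quantum affine sl(M|N). Wu and Zhang [WZ] showed that every simple integrable level-zero module with finite-dimensional weight spaces is a summand of the loop module of one of them. The basic problem left by these classifications is to compute the irreducible characters.

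For ordinary quantum affine algebras of classical type, irreducible q-characters are given by the Kazhdan–Lusztig algorithm of Nakajima and Hernandez. This is proved in [Na] for types A and D, in [FHOO] for type B, and in [FQ] for type C. For superalgebras, the best results I know are the following.

* **Quantum affine sl(M|N).** Kwon and Lee [KL] relate polynomial modules to ordinary type A. Kirillov–Reshetikhin modules and their limits are treated in [Z2]. Lee [Le] proposes a Frenkel–Mukhin algorithm beyond polynomial modules, and shows that it fails for some simple modules.
* **Super Yangians of type A.** Cheng and Wang [CW] give canonical basis character formulas for finite W-superalgebras of type A. These algebras are quotients of shifted super Yangians; see [LP].
* **Orthosymplectic types.** Huang and Lu [HL] treat the classification of finite-dimensional simple modules over the super Yangians. Kwon, Lee and Okado [KLO] establish a duality for oscillator representations. They note that a complete quantum affine version of the super duality of [CLW] remains to be developed.
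* **Shuffle algebras.** The papers [Ne, NT] realize the underlying spaces of simple modules as quotients of shuffle algebras.

This paper solves the character problem uniformly, including non-polynomial modules and the orthosymplectic types. We do not treat osp(1|2N), the exceptional superalgebras, or nonzero level.

### 1.2. Setting

Fix q ∈ ℂ\*, not a root of unity, and a square root of q. A *multiset* is a finite multiset in ℂ\*, regarded as an effective divisor. Let τ be multiplication of points by q². Fix a total order on ℂ\* with a < τa for all a.

Let s = (s₁,…,sₙ) be a sequence of signs with s₁ = +, containing n₊ plus signs and n₋ minus signs. The set of Dynkin nodes is I = H ⊔ {1,…,n−1}. We call H the *head* and the other nodes the *tail*. The symmetrized Cartan matrix has
$$b_{ii}=s_i+s_{i+1},\qquad b_{i,i+1}=-s_{i+1}$$
on the tail. Its other nonzero entries, for h ∈ H, are given by this table.

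| type | size of H | $b_{hh}$ | $b_{1h}$ | Lie superalgebra |
|---|---|---|---|---|
| A | 0 | | | sl(n₊∣n₋) |
| B | 1 | 1 | −1 | osp(2n₊+1∣2n₋) |
| C | 1 | 4 | −2 | osp(2n₋∣2n₊) |
| D | 2 | 2 | −1 | osp(2n₊+2∣2n₋) |

The odd nodes are the tail nodes with $s_i\ne s_{i+1}$. Up to q ↦ q⁻¹, the table includes the distinguished diagrams of all sl(M|N) and all osp(M|2N) with M ≥ 2. When all signs are +, we call the algebra *ordinary*.

Put $\kappa_h=1$ and $\kappa_i=q^{s_1+\dots+s_i}$, and define
$$g_{ij}(z,w)=\frac{q^{-b_{ij}}\kappa_iz-\kappa_jw}{\kappa_iz-q^{-b_{ij}}\kappa_jw}.$$
The κ's only rescale the usual spectral parameters.

We write the Drinfeld generators as $e_i(\phi),f_i(\phi)$, linear in $\phi\in\mathbb C[z^{\pm1}]$. There are also commuting Cartan currents $\Psi_i(z)$, each with an expansion at ∞ and one at 0. Let ∮F denote the constant term of F at ∞ minus its constant term at 0. For rational F, this is the sum of the residues of F dz/z on ℂ\*. The relations of the quantum loop superalgebra [Y, BFK] include
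$$\Psi_i(z)f_j(\chi)=f_j\big(g_{ij}(z,\cdot)\chi\big)\Psi_i(z),\qquad \Psi_i(z)e_j(\chi)=e_j\big(g_{ij}(z,\cdot)^{-1}\chi\big)\Psi_i(z),\tag{R1}$$
$$[e_i(\phi),f_j(\chi)]=\delta_{ij}\gamma_i\oint\phi\chi\Psi_i.\tag{R2}$$
The constants $\gamma_i\neq0$ can be changed by rescaling $e_i$. These relations already determine the simple highest ℓ-weight modules (§2), so the choice of super Serre relations plays no role.

A *rational ℓ-weight* is a tuple $\psi=(\psi_i)_{i\in I}$ of rational functions that are regular and nonzero at 0 and ∞. Let L(ψ) be the simple module generated by a vector v with $e_i(\phi)v=0$ and $\Psi_iv=\psi_iv$. Every finite-dimensional simple highest ℓ-weight module has this form. In particular, so do the modules V(P,f,c,Q) of [Z1, WZ].

There is a decomposition $L(\psi)=\bigoplus_xL(\psi)_x$, constructed in §2, over tuples of multisets $x=(x_j)_{j\in I}$. On $L(\psi)_x$ the current $\Psi_i$ has generalized eigenvalue
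$$\psi_i(z)\prod_j\prod_{w\in x_j}g_{ij}(z,w).\tag{1}$$
The q-character is the collection of numbers $\dim L(\psi)_x$.

Call $\psi_i$ *dominant* if it is a product of factors $(q_iz-q_i^{-1}y)/(z-y)$, where $q_i=q^{b_{ii}/2}$. For an ordinary algebra, the finite-dimensional simple modules of type 1 are the L(ψ) with all $\psi_i$ dominant [CP1].

Finally, put
$$\theta_\pm(z,y)=\frac{q^{\pm1}z-q^{\mp1}y}{z-y},\qquad\text{so that }\ \theta_-(z,y)=\theta_+(y,z).$$
A *content* is a sequence A = (A₁, A₂,…) of multisets, almost all empty. It defines a tail ℓ-weight
$$\psi_i^{s,A}(z)=\prod_{y\in A_i}\theta_{s_i}(z,y)\prod_{y\in A_{i+1}}\theta_{s_{i+1}}(y,z).$$
We write $\psi^{+,A}$ when all signs are +.

### 1.3. Results

Let ψ be a rational ℓ-weight and Ω ⊂ ℂ\* a finite set. Section 4 constructs, by a finite combinatorial procedure, two contents A and B and a dominant ordinary ℓ-weight
$$\psi^\natural=\big((\psi^\natural_h)_{h\in H},\ \psi^{+,B}\big).$$

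Given x, define a multiset x₀ as follows. In types A, B and D put $x_0=\sum_{h\in H}x_h$. In type C put $x_0=\sum_{w\in x_h}([qw]+[q^{-1}w])$. Put xₙ = 0 and
$$C_i=A_i+x_{i-1}-x_i\qquad(1\le i\le n).\tag{2}$$

If all $C_i$ are effective, form a longer content $C^\natural$. Keep C₁. Replace each $C_i=\sum_a m_a[a]$, for i ≥ 2, by the list of its nonzero parts $m_a[a]$. List them in increasing order of a if $s_i=+$, and in decreasing order if $s_i=-$. Then put
$$x^\natural_h=x_h,\qquad x_i^\natural=\sum_{j>i}(C_j^\natural-B_j).$$

**Theorem.** *Let x be supported in Ω. If some $C_i$ is not effective, then $L(\psi)_x=0$. Otherwise*
$$\boxed{\ \dim L(\psi)_x=\dim L(\psi^\natural)_{x^\natural}.\ }$$
*Here $L(\psi^\natural)$ is a finite-dimensional simple module over the ordinary quantum loop algebra with the same head and K plus signs. Any K ≥ 2 that is at least the lengths of B and $C^\natural$ may be used. The right side is 0 if $x^\natural$ is not effective.*

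**Corollary 1.** *Every coefficient of the q-character of every L(ψ) is computed by the Kazhdan–Lusztig algorithm of the corresponding ordinary type. If L(ψ) is finite-dimensional, this gives its whole q-character, and hence its character and dimension, in finitely many steps.*

**Corollary 2.** *The same holds for simple modules with rational highest ℓ-weight over the super Yangians of these Lie superalgebras.*

In type A we also obtain a finite tableau formula (§6).

The proof has two main steps. First, a given multiplicity depends only on the orders of ψ at finitely many points. By adding distant zeros and poles, we can therefore assume that the tail acts through affine Hecke algebra modules. Second, we change the signs of the tail while keeping these Hecke modules and the head operators. The result is again a simple module.

## 2. Locality

The residue description in this section follows ideas of Neguț [Ne]. We allow an infinite tail.

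A *ψ-module* is a space graded by finitely supported $\nu\in\mathbb Z^I$, with commuting operators $p_{j,r}$ (r ∈ ℤ) such that $p_{j,0}=\nu_j$, and with operators $e_i(\phi),f_i(\phi)$ satisfying (R2) and
$$[p_{j,r},f_i(\chi)]=\delta_{ij}f_i(z^r\chi),\qquad[p_{j,r},e_i(\chi)]=-\delta_{ij}e_i(z^r\chi).\tag{P}$$
Here $\Psi_i$ is *defined* by expanding (1) and replacing the r-th power sum of $x_j$ by $p_{j,r}$. Relation (R1) follows from (P).

For i ≠ j we may use ordinary commutators in (R2). Indeed, multiplying $e_i$ and $f_i$, for each odd node i, by $\prod_{j<i,\ j\text{ an odd node}}(-1)^{\nu_j}$ passes between the two conventions.

For a word **i** = (i₁,…,i_ℓ), extend the expression $f_{i_1}(\chi_1)\cdots f_{i_\ell}(\chi_\ell)v$ linearly to symbols $F_{\mathbf i}(\chi)$ with $\chi\in\mathbb C[z_1^{\pm1},\dots,z_\ell^{\pm1}]$. Relations (R1) and (R2) force
$$e_j(\phi)F_{\mathbf i}(\chi)=\gamma_j\sum_{k:\,i_k=j}\pm F_{\mathbf i\setminus k}\Big(\oint_{z_k}\phi(z_k)\,\chi\,\psi_j(z_k)\prod_{l>k}g_{j,i_l}(z_k,z_l)\Big).$$
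This formula makes the free span of the symbols a ψ-module, with $p_{j,r}$ multiplying χ by $\sum_{i_k=j}z_k^r$.

Apply $e_{j_1},\dots,e_{j_\ell}$ successively and take the coefficient of v. Up to a nonzero constant, this gives the pairing
$$\sum_\sigma\pm\oint_{z_{\sigma(\ell)}}\!\cdots\oint_{z_{\sigma(1)}}\phi(z_{\sigma(1)},\dots,z_{\sigma(\ell)})\,\chi(z)\prod_k\psi_{i_k}(z_k)\prod_{\substack{k<l\\ \sigma^{-1}(k)<\sigma^{-1}(l)}}g_{i_ki_l}(z_k,z_l).\tag{3}$$
The sum is over permutations with $i_{\sigma(t)}=j_t$, and the signs do not depend on ψ.

The kernel of (3) is the largest proper submodule, and the quotient is L(ψ). In particular we have the following **recognition principle**. If a ψ-module has no nonzero proper graded submodule, and contains a nonzero vector killed by all e's and p's, then it is isomorphic to L(ψ).

We define $L(\psi)_x$ to be the joint generalized eigenspace on which $p_{j,r}$ has eigenvalue $p_r(x_j):=\sum_{w\in x_j}w^r$.

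**Lemma 1.**

(a) *Each graded piece of L(ψ) is finite-dimensional and is a sum of spaces $L(\psi)_x$. If $L(\psi)_x\neq0$ and x has ℓ points, then each point is $q^c$ times a pole of some $\psi_i$, with |c| ≤ 4ℓ.*

(b) *If $x_j=0$ outside J ⊂ I, then $L(\psi)_x$ is the same as for the subdiagram J.*

(c) *If, for every i, the function $\psi_i'/\psi_i$ is regular and nonzero at the points of $x_i$, then $\dim L(\psi')_x=\dim L(\psi)_x$.*

(d) *For a single odd node, $\sum_x\dim L(\psi)_x\prod_{a\in x}t_a=\prod_a(1+t_a)$, where the last product is over the poles of ψ with multiplicity.*

*Proof.* The poles of $g_{ij}$ lie at $z=q^cw$ with |c| ≤ 4. Choose a finite set $\Omega_\ell$ containing the poles of ψ, and in (c) also those of ψ′. Put $\Omega_t=\bigcup_{|c|\le4}q^c\Omega_{t+1}$. In (3) we may integrate $z_{\sigma(t)}$ over circles of radius $\varepsilon_t$ around the points of $\Omega_t$, where $1\gg\varepsilon_1\gg\dots\gg\varepsilon_\ell$.

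Thus (3) is a finite sum of integrals over small tori centred at points $(a_1,\dots,a_\ell)$. Near its centre, each integrand is a holomorphic function divided by a product of linear forms vanishing there. Shrinking all radii by a common factor does not change the integral. Hence the integral depends only on a finite jet of φχ at the centre.

Let $\langle\,,\rangle_x$ be the sum of the terms with $\sum_{i_k=j}[a_k]=x_j$ for all j. By the Chinese remainder theorem, some polynomial in the $p_{j,r}$ equals 1 to high order at x and 0 to high order at the other tuples that occur. Multiplication by it cuts (3) down to $\langle\,,\rangle_x$. Therefore
$$\dim L(\psi)_x=\operatorname{rank}\langle\,,\rangle_x.$$
This proves (a) and (b).

Replacing ψ by ψ′ multiplies the relevant jets of χ by the unit $\prod_k(\psi'_{i_k}/\psi_{i_k})(z_k)$. This preserves the rank and proves (c).

For a single odd node we have g = 1, and (3) is the determinant of the pairings $\oint\phi_k\chi_l\psi$. So L(ψ) is the exterior algebra of $\mathbb C[z^{\pm1}]/(Q)$, where Q is the denominator of ψ. This proves (d). ∎

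Direct substitution gives, on the tail,
$$g_{i,i-1}=\theta_{s_i}(z,w),\qquad g_{ii}=\frac{\theta_{s_{i+1}}(w,z)}{\theta_{s_i}(z,w)},\qquad g_{i,i+1}=\theta_{s_{i+1}}(w,z)^{-1}.$$
Also $g_{1h}=\theta_+(z,w)$ in types B and D, and $g_{1h}=\theta_+(z,qw)\theta_+(z,q^{-1}w)$ in type C. Hence, with C as in (2),
$$\psi_i^{s,A}(z)\prod_j\prod_{w\in x_j}g_{ij}(z,w)=\psi_i^{s,C}(z).\tag{4}$$

## 3. The tail and the affine Hecke algebra

In this section there is no head, and s is an arbitrary infinite sequence of signs.

### 3.1. Standard facts

The affine Hecke algebra $\mathcal H_d$ of $GL_d$ has generators $T_1,\dots,T_{d-1}$ and $y_1^{\pm1},\dots,y_d^{\pm1}$. We normalize it by $(T_l-q)(T_l+q^{-1})=0$ and $T_ly_lT_l=y_{l+1}$. Let $E_d^\pm$ be the idempotent of the finite Hecke algebra on which every $T_l$ acts by $\pm q^{\pm1}$. Write [k] for the symmetric q-integer.

The algebra acts faithfully on $\mathbb C[y_1^{\pm1},\dots,y_d^{\pm1}]$ by
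$$T_l+q^{-1}=(1+\sigma_l)\circ\theta_+(y_{l+1},y_l),$$
where $\sigma_l$ exchanges $y_l$ and $y_{l+1}$. In this representation [Ma, §5.5],
$$[d]!\,E_d^\pm=\prod_{a<b}\lambda_\pm(y_a,y_b)\circ\sum_{w\in S_d}w\circ\prod_{a<b}\mu_\pm(y_a,y_b),\tag{5}$$
where
$$\lambda_+=1,\quad\mu_+(y,y')=\theta_+(y',y),\quad\lambda_-(y,y')=qy-q^{-1}y',\quad\mu_-(y,y')=\frac1{y-y'}.$$

For a finite-dimensional module W and a word $\mathbf w\in(\mathbb C^*)^d$, let $W[\mathbf w]$ be the generalized eigenspace of $(y_1,\dots,y_d)$. A *±-segment* is a one-dimensional module with $T_l=\pm q^{\pm1}$. Its word has the form $(a,\tau^{\pm1}a,\tau^{\pm2}a,\dots)$. We use two standard facts [Ze, GV].

* For either sign, induction products of segments of that sign span the Grothendieck group.
* The words of an induction product are the shuffles of the words of its factors, with multiplicity.

### 3.2. Schur–Weyl modules

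We use the affine Schur–Weyl functor in terms of currents; compare [CP2, VV]. A *weight* is a sequence k = (k₁, k₂,…) of nonnegative integers with sum d. It cuts the positions 1,…,d into consecutive blocks. Put
$$E_k=E^{s_1}_{k_1}\otimes E^{s_2}_{k_2}\otimes\cdots,\qquad S_s(W)=\bigoplus_kE_kW.$$

Let $t=k_1+\dots+k_i$. Let k′ be obtained from k by moving the last position of block i into block i+1. Let k″ be obtained by moving the first position of block i+1 into block i. On $E_kW$ define
$$f_i(\phi)=[k_{i+1}+1]\,E_{k'}\,\phi(y_t),\qquad e_i(\phi)=[k_i+1]\,E_{k''}\,\phi(y_{t+1}).\tag{6}$$
An operator is zero if the block it draws from is empty.

Let $Y_i$ be the set of variables in block i, and let $c_{i,r}$ be its r-th power sum. Put $\Psi_i=\psi_i^{s,Y}$.

**Lemma 2.** *We have $[c_{j,r},f_i(\phi)]=(\delta_{j,i+1}-\delta_{ji})f_i(z^r\phi)$, and the same with the opposite sign for $e_i$. For i ≠ j, the operators $e_i(\phi)$ and $f_j(\chi)$ commute. Finally,*
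$$s_i\,e_i(\phi)f_i(\chi)-s_{i+1}\,f_i(\chi)e_i(\phi)=\frac1{q-q^{-1}}\oint\phi\chi\Psi_i.\tag{7}$$

*Proof.* The first assertion holds because block-symmetric polynomials commute with $E_k$.

Let i ≠ j, and consider the intermediate idempotent in either composite. The block enlarged by the first move loses nothing in the second move, so its idempotent is absorbed on the left. The idempotents of all other blocks are absorbed on the right. So both composites have the form $E_{\rm target}\,\phi(y_a)\chi(y_b)E_k$ times a scalar. The positions a, b and the scalar are the same in both orders by (6).

It suffices to prove (7) in the polynomial representation. By (5), the image of $E_k$ consists of block-symmetric polynomials P times the product of the λ's within blocks. Write $(X,Y)=(Y_i,Y_{i+1})$ and $(\epsilon,\eta)=(s_i,s_{i+1})$. By (5), the operators act on P by
$$(f_i(\chi)P)(X,Y)=\sum_{y\in Y}\chi(y)P(X\cup y,Y\setminus y)\prod_{u\in X}\lambda_\epsilon(u,y)\prod_{u\in Y\setminus y}\mu_\eta(y,u),$$
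$$(e_i(\phi)P)(X,Y)=\sum_{y\in X}\phi(y)P(X\setminus y,Y\cup y)\prod_{u\in X\setminus y}\mu_\epsilon(u,y)\prod_{u\in Y}\lambda_\eta(y,u).$$

Consider the terms that exchange y ∈ X with y′ ∈ Y. Up to a common factor, the coefficient in $e_if_i$ is $\lambda_\eta(y,y')\mu_\eta(y',y)=\eta\,\theta_+(y,y')$. In $f_ie_i$ it is $\epsilon\,\theta_+(y,y')$. These terms cancel in (7).

Since $\lambda_\pm(u,y)\mu_\pm(u,y)=\theta_\pm(y,u)$, the remaining part of $e_if_i$ is multiplication by
$$\sum_{y\in X}\phi(y)\chi(y)\prod_{u\in X\setminus y}\theta_\epsilon(y,u)\prod_{u\in Y}\theta_\eta(u,y).$$
Multiplied by $\epsilon(q-q^{-1})$, this is the sum of the residues of $\phi\chi\Psi_i\,dz/z$ at the points of X. Likewise, the remaining part of $f_ie_i$, multiplied by $-\eta(q-q^{-1})$, is the sum of the residues at the points of Y. ∎

**Lemma 3.** *Every element of $E_{k'}\mathcal H_dE_k$, for arbitrary weights k and k′, is obtained through (6) from a noncommutative polynomial in the e's and f's. If $k_1=k_1'$, the maps that come from the Hecke algebra of the last d−k₁ positions are obtained using only nodes i ≥ 2, by polynomials independent of k₁.*

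*Proof.* Let ω = (1,…,1,0,…), so that $E_\omega=1$. A move into an empty block, with φ = 1, is an inclusion of subspaces of W. Starting from k, move the positions far to the right, last position first, until each is alone in its block. Then move them back to ω. This realizes the inclusion $E_kW\to W$. The reverse path realizes a nonzero multiple of the projection $E_k$.

On weight ω, for l < d, the operator $e_l(1)f_l(1)$ is $[2]E_2^{s_{l+1}}$ in positions l, l+1. This yields $T_l$. Also $e_d(z^{\pm1})f_d(1)=y_d^{\pm1}$. These elements generate $\mathcal H_d$.

The last assertion is the first one applied to (s₂, s₃,…). ∎

For a content C, let $S_s(W)_C$ be the generalized eigenspace on which $c_{i,r}$ has eigenvalue $p_r(C_i)$. Let $\mathbf w_s(C)$ be the word that lists C₁, C₂,… in turn, with $C_i$ weakly increasing if $s_i=+$ and weakly decreasing if $s_i=-$. Let C! be the product of the factorials of all multiplicities in all the $C_i$.

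**Lemma 4.** $\dim S_s(W)_C=\dim W[\mathbf w_s(C)]\,/\,C!$.

*Proof.* Both sides depend only on the restriction of W to $\bigotimes_i\mathcal H_{|C_i|}$. They are additive, and multiplicative on outer tensor products. So we may assume that there is one block, of sign ε, and that W is a product of ε-segments.

Both sides vanish unless the segments have total content C. In that case the left side is 1, by Frobenius reciprocity for the finite Hecke algebra. The segment words are strictly monotone in the direction ε, so exactly C! of their shuffles equal $\mathbf w_s(C)$. ∎

Define
$$\chi_s(W)=\sum_C\dim S_s(W)_C\;u^C,\qquad u^C=\prod_i\prod_{a\in C_i}u_{i,a}.$$
This character is multiplicative under induction products. Indeed, the series $\sum_Cu^C\mathbf w_s(C)/C!$ is an ordered product of exponentials of letters. It is therefore group-like for the coproduct dual to the shuffle product.

### 3.3. Highest contents

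**Lemma 5.** *Let W be simple. There is a content $A=A_s(W)$ such that $S_s(W)\cong L(\psi^{s,A})$, with $S_s(W)_C=L(\psi^{s,A})_x$ for C and x related by (2) with x₀ = 0. Moreover $A_i=0$ for i > d. The set of all contents $A_s(W)$ is closed under addition.*

*Proof.* By Lemma 3, $S_s(W)$ has no nonzero proper graded submodule. Among the weights with $E_kW\ne0$, choose one minimizing $\sum ik_i$. Choose in this weight space a joint eigenvector of the $c_{i,r}$, and let A be its content. This vector is killed by all $e_i$.

Put
$$p_{i,r}=\sum_{j>i}\big(c_{j,r}-p_r(A_j)\big).\tag{8}$$
The central element $\sum_jc_{j,r}$ acts by a scalar, so (8) gives $p_{0,r}=0$. By Lemma 2 and (4), $S_s(W)$ is a $\psi^{s,A}$-module. The recognition principle now applies.

If $k_i=0<k_{i+1}$, then $e_i(1)$ is injective on $E_kW$. So no empty block of A precedes a nonempty one, and $A_i=0$ for i > d.

By (2), $u^A$ is the unique leading monomial of $\chi_s(W)$ for the lexicographic order on (|C₁|, |C₂|,…). Leading monomials multiply. Hence some composition factor of the induction product of W and W′ has highest content $A_s(W)+A_s(W')$. ∎

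The next lemma is a form of the odd reflection rule of Molev [Mo] and Lu [Lu]. The proof uses the whirl–curl relation of Lam and Pylyavskyy [LaP].

**Lemma 6.** *Suppose s′ has signs (−,+) in places i, i+1, and s is obtained by exchanging them. Let (X,Y) be the entries of $A_{s'}(W)$ in these places. Write $(1-\tau^{-1})(X+Y)=D^+-D^-$, with $D^\pm$ effective and disjoint. Then $A_s(W)$ is obtained from $A_{s'}(W)$ by*
$$(X,Y)\longmapsto(\tau^{-1}Y+D^+,\ \tau^{-1}X-D^-).\tag{9}$$

*Proof.* Denote the variables of the plus and minus blocks in question by $u_a,v_a$ for s, and by $u'_a,v'_a$ for s′. Put $w_a=u'_a+v'_a$ and substitute
$$u_a=u'_{\tau a}\,w_a/w_{\tau a},\qquad v_a=v'_{\tau a}\,w_a/w_{\tau a}.$$
We claim that this turns $\chi_s(W)$ into $\chi_{s'}(W)$.

By multiplicativity it suffices to check +-segments. Let U be the matrix with entries $u_a$ in positions (a, τa), and define V, U′, V′ likewise. The contribution of the two blocks to the character of a segment is an entry of $(1-U)^{-1}(1+V)$ for s. For s′ it is the same entry of $(1+V')(1-U')^{-1}$. These matrices are equal, because U+V = U′+V′ and VU′ = UV′. This proves the claim.

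Now treat the two blocks as one, and take the part of lexicographically maximal multidegree. The substitution preserves this multidegree. The part in question consists of the terms with $x_j=0$ for all j ≠ i.

Let $(\bar X,\bar Y)$ be the two entries of $A_s(W)$. The divisor of poles minus zeros of $\psi_i^{s,A_s(W)}$ is $\bar D=(1-\tau^{-1})(\bar X+\bar Y)$. By Lemma 1(d), the leading part of $\chi_s(W)$ is the monomial of the other blocks times
$$u^{\bar X-\bar D^+}v^{\bar Y}w^{\bar D^+}=(u')^{\tau(\bar X-\bar D^+)}(v')^{\tau\bar Y}w^{\tau\bar D^-}.$$
Taking the term of highest degree in v′ gives $X=\tau(\bar Y+\bar D^-)$ and $Y=\tau(\bar X-\bar D^+)$. The other blocks are unchanged. It follows that $X+Y=\bar X+\bar Y$, so $\bar D^\pm=D^\pm$. Solving for $\bar X,\bar Y$ gives (9). ∎

## 4. Construction of A, B and ψ♮

Return to the setting of the Theorem, and extend s by infinitely many plus signs.

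**Rectangles.** Take a rectangular Young diagram and label the box in row r and column c by $\tau^{c-r}a$. For j = 1, 2,… successively, remove the top remaining row if $s_j=+$, and the leftmost remaining column if $s_j=-$. Let $R_j$ be the multiset of labels removed at step j.

The content R is of the form $A_s(W)$. To see this, let W be the evaluation module of this rectangle. By Young's seminormal form, its words are the label sequences of the standard tableaux. A weakly increasing initial part of such a word lies in the top row, and a weakly decreasing one lies in the first column. Lemma 4 and induction show that $u^R$ is the leading monomial of $\chi_s(W)$.

**Construction of A.** The divisor of poles minus zeros of $\psi_i^{s,A}$ is
$$D_i(A)=(1-\tau^{-s_i})A_i+(1-\tau^{s_{i+1}})A_{i+1}.$$
Given i and l ≥ 1, choose the rectangle that is exhausted at step i with $|R_i|=l$. Then $D_j(R)=0$ for j > i, and
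$$D_i(R)=[b]-[\tau^{-s_il}b],$$
where b can be prescribed freely. By taking l large, we can make the restriction of $D_i(R)$ to Ω equal to [a] or to −[a], for any given a ∈ Ω.

Add such contents for i = n−1, n−2,…,1 in turn. At stage i, correct $D_i$ on Ω so that it matches $\psi_i$. This does not disturb the nodes already treated. The resulting content A has $\psi_i^{s,A}/\psi_i$ regular and nonzero on Ω for all i < n. By Lemma 5, $A=A_s(W_0)$ for a simple Hecke module W₀.

**Construction of $\psi_h^\natural$.** A product of dominant factors along a $q_h^2$-string of length l has divisor of poles minus zeros equal to $[b]-[q_h^{-2l}b]$. In the same way, we can therefore choose a dominant $\psi_h^\natural$ with $\psi_h^\natural/\psi_h$ regular and nonzero on Ω.

**Construction of B.** Let $d_0=\sum|A_i|$. Starting from A, use (9) to move the minus signs to the right until the first d₀ signs are all +. Call the resulting content B.

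By Lemma 5, a leading monomial involves only the first d₀ blocks, so it depends only on the first d₀ signs. Hence Lemma 6 gives $B=A_+(W_0)$. The finite-rank truncations of $S_+(W_0)$ are finite-dimensional, so $\psi^{+,B}$ is dominant. No reflection involves the first place, because s₁ = +. Therefore
$$B_1=A_1,\qquad\sum_{j\ge2}B_j=\sum_{j\ge2}A_j.\tag{10}$$

## 5. Super duality

Put $\psi'=((\psi^\natural_h)_h,\psi^{s,A})$. In this section both $L(\psi')$ and the ordinary module $L=L(\psi^\natural)$ have infinite tails.

**Proposition.** *There are finite-dimensional affine Hecke modules $W^\nu$, for $\nu\in\mathbb N^H$, with commuting endomorphisms $p_{h,r}$, such that*
$$L(\psi^\natural)\cong\bigoplus_\nu S_+(W^\nu),\qquad L(\psi')\cong\bigoplus_\nu S_s(W^\nu).$$
*Both isomorphisms respect the $p_{h,r}$. Let $p_{0,r}$ be the power sum of x₀, expressed in the $p_{h,r}$. Then $c_{i,r}$ corresponds to $p_r(B_i)+p_{i-1,r}-p_{i,r}$ in the first module, and to $p_r(A_i)+p_{i-1,r}-p_{i,r}$ in the second.*

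We use the following theorem of Chari and Pressley [CP2, Theorem 4.2]. Let K > d, and let V be the vector representation of $U_q(\mathfrak{sl}_K)$. Suppose that all $U_q(\mathfrak{sl}_K)$-constituents of a finite-dimensional $U_q(L\mathfrak{sl}_K)$-module occur in $V^{\otimes d}$. Then the module is the Schur–Weyl image of an $\mathcal H_d$-module. In particular, it is a quotient of a direct sum of copies of
$$\mathbb V=V[z_1^{\pm1}]\otimes\dots\otimes V[z_d^{\pm1}].$$

*Proof of the Proposition.*

**Step 1: the Hecke modules.** By Lemma 1(b), L is the union of the finite-dimensional simple modules $L^{(K)}$ for the diagrams H ∪ {1,…,K−1}. So all relations of the ordinary quantum loop algebra hold on L. In particular, the head operators commute with $e_i$ and $f_i$ for i ≥ 2.

Let $L^\nu$ be the part of L of head degree ν. Define
$$\tilde c_{i,r}=p_r(B_i)+p_{i-1,r}-p_{i,r},\qquad k_i=\tilde c_{i,0}.$$
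The sum $d=\sum k_i$ is constant on $L^\nu$. For large K, the Weyl group $S_K$ permutes the weights (k₁,…,k_K) of $L^\nu\cap L^{(K)}$. The last coordinate is always nonnegative, so all $k_i$ are nonnegative. Thus the theorem of Chari and Pressley applies to $L^\nu\cap L^{(K)}$.

Let ξ be a polynomial in the tail operators that takes weight k to weight k′. Suppose that (6), with all signs +, assigns to it the zero element of $E_{k'}\mathcal H_dE_k$. We claim that ξ kills $L^\nu_k$.

Take K large. Multiply ξ on the right by a polynomial in the $\Psi_i(\infty)$ that projects onto k among the weights with K parts and sum d. Call the product ξ′. By Lemma 5, for any $a_1,\dots,a_d$ there is a simple W with $A_+(W)=(\sum[a_j],0,\dots)$. So ξ′ kills the simple $U_q(L\mathfrak{sl}_K)$-module with highest ℓ-weight $(\prod_j\theta_+(z,a_j),1,\dots,1)$.

For generic parameters, these simple modules are the fibres of $\mathbb V$. Since $\mathbb V$ is free over $\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$, the element ξ′ kills $\mathbb V$. Hence it kills $L^\nu\cap L^{(K)}$, which proves the claim.

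By the claim and Lemma 3, the spaces $E_{k'}\mathcal H_dE_k$ act from $L_k^\nu$ to $L^\nu_{k'}$, compatibly with composition. Thus $W^\nu:=L^\nu_\omega$ is an $\mathcal H_d$-module. The element $E_k$, viewed as a map from weight k to ω and from ω to k, identifies $L_k^\nu$ with $E_kW^\nu$. So $L^\nu\cong S_+(W^\nu)$, compatibly with the tail operators. The $p_{h,r}$ commute with the tail, so they are endomorphisms of $W^\nu$. Also $W^0\cong W_0$, since $L^0\cong S_+(W_0)$.

It remains to show that $\tilde c_{i,r}=c_{i,r}$. The two actions of $\Psi_i$ agree, since $\Psi_i$ is determined by (R2) and the weight. Use (4) and take logarithms. For r ≠ 0, the differences $\delta_i=\tilde c_{i,r}-c_{i,r}$ satisfy
$$(1-q^{-2r})\delta_i+(1-q^{2r})\delta_{i+1}=0.$$
On a fixed weight space $\delta_i=0$ for large i. Hence all $\delta_i$ vanish.

**Step 2: the head operators.** Write $E^+_{k_1}W^\nu$ for the image of the symmetrizer of the first k₁ positions, and put l = d−k₁. This is the space of weight $(k_1,1^l)$ in $L^\nu$.

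A head operator changes ν and k₁, and leaves k₂, k₃,… unchanged. It therefore gives maps
$$E^+_{k_1}W^\nu\longrightarrow E^+_{k_1'}W^{\nu'}\tag{11}$$
with the same l on both sides. The map is zero if k₁′ < 0.

Head operators commute with the nodes i ≥ 2. By the second part of Lemma 3, this has two consequences.

* The maps (11) commute with the affine Hecke algebra $\mathcal H_l$ of the last l positions.
* On every weight space (k₁, k₂,…) of L, the head operator is the restriction of (11).

Now put $\mathcal M=\bigoplus_\nu S_s(W^\nu)$. Since s₁ = +, each weight space of $\mathcal M$ is the image in $E^+_{k_1}W^\nu$ of an idempotent of $\mathcal H_l$. So the maps (11) restrict to $\mathcal M$, and we take them as its head operators. The tail acts by (6). The $p_{h,r}$ act through $W^\nu$, and we define $p_{i,r}$ for i ≥ 1 by (8).

**Step 3: $\mathcal M$ is a ψ′-module.** By (10), $p_{1,r}$ is given by the same operator on $E^+_{k_1}W^\nu$ for $\mathcal M$ as for L. We also have
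$$c_{i,r}=p_r(A_i)+p_{i-1,r}-p_{i,r}$$
on $\mathcal M$. For i ≥ 2 this follows from (8). For i = 1 it follows from Step 1 and A₁ = B₁. We now check (P) and (R2) for each pair of nodes.

*Two tail nodes.* The relations follow from Lemma 2 and (4).

*Two head nodes.* The relations involve only the maps (11), the $p_{h,r}$ and the $p_{1,r}$. The functions $\psi_h^\natural$, $g_{hh'}$ and $g_{h1}$ are the same for both diagrams. So these relations are restrictions of relations in L.

*A head node and a tail node, relation (P).* The $p_{h,r}$ are Hecke endomorphisms, so they commute with the tail operators. The $p_{i,r}$ with i ≥ 1 lie in $\mathcal H_l$, so they commute with the head operators.

*A head node and a node i ≥ 2, relation (R2).* The operators $e_i,f_i$ act by elements of $\mathcal H_l$ that do not depend on k₁. So they commute with (11).

*A head node and node 1, relation (R2).* On $E^+_{k_1}W^\nu$ consider the maps
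$$F=\phi(y_{k_1}),\qquad G=[k_1+1]\,E^+_{k_1+1}\,\phi(y_{k_1+1}).$$
They take values in $E^+_{k_1-1}W^\nu$ and $E^+_{k_1+1}W^\nu$ respectively. In L, the map F is $f_1(\phi)$ on weight $(k_1,0,1^l)$, and G is $e_1(\phi)$ on weight $(k_1,1^l)$. Hence F commutes with $e_h$, and G commutes with $f_h$.

On $\mathcal M$, formula (6) shows that $e_1(\phi)$ is a restriction of G when k₂ > 0, and is zero when k₂ = 0. The operator $f_1(\phi)$ is F followed by an element of $\mathcal H_{l+1}$ that does not depend on k₁. Therefore $[e_1,f_h]=[e_h,f_1]=0$ on $\mathcal M$.

**Step 4: $\mathcal M$ is simple.** Let $\mathcal M'$ be a nonzero graded submodule. By Lemma 3, $\mathcal M'=\bigoplus S_s(U^\nu)$ for Hecke submodules $U^\nu\subset W^\nu$.

Its spaces of weight $(k_1,1^l)$ are the $E^+_{k_1}U^\nu$, so this family of subspaces is preserved by the maps (11). By Step 2, $\bigoplus S_+(U^\nu)\subset L$ is then stable under the head operators as well as the tail operators. Since L is simple, $U^\nu=W^\nu$ for all ν. Thus $\mathcal M'=\mathcal M$.

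The highest vector of $S_s(W^0)$ has content A and head degree 0. It is killed by all e's and p's. The recognition principle gives $\mathcal M\cong L(\psi')$. ∎

## 6. Proofs of the main results

**Proof of the Theorem.** By §4 and Lemma 1(b),(c), we have $\dim L(\psi)_x=\dim L(\psi')_x$.

Let $W\subset W^\nu$ be the generalized eigenspace of the $p_{h,r}$ corresponding to $(x_h)_{h\in H}$. It is a Hecke submodule. By the Proposition, $L(\psi')_x$ is the generalized eigenspace in $S_s(W)$ on which $c_{i,r}$ has eigenvalue $p_r(C_i)$. A divisor is determined by its power sums, so this space is zero unless C is effective.

Suppose C is effective. By (10), $x_1^\natural=x_1$. It follows that $C_i^\natural=B_i+x^\natural_{i-1}-x_i^\natural$ for all i ≥ 1, where $x_0^\natural=x_0$. The Proposition gives
$$L(\psi')_x=S_s(W)_C,\qquad L(\psi^\natural)_{x^\natural}=S_+(W)_{C^\natural}.$$
By construction, $\mathbf w_s(C)=\mathbf w_+(C^\natural)$ and $C!=C^\natural!$. Lemma 4 shows that the two dimensions are equal. Lemma 1(b) then replaces the infinite ordinary tail by a finite one. ∎

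**Proof of Corollary 1.** By Lemma 1(a), one explicit finite set Ω contains the supports of all x that occur and have at most ℓ points. The Theorem expresses their multiplicities as coefficients of the q-character of a single finite-dimensional simple ordinary module. That q-character is computed by [Na, FHOO, FQ].

If no x with exactly ℓ points occurs, then no larger x occurs, because L(ψ) is generated from v by the f's. For finite-dimensional L(ψ), the computation therefore terminates. ∎

**Proof of Corollary 2.** We compare local pairings, in the spirit of [GTL]. In the Drinfeld presentation of the super Yangian (see [FT]), relations (R1) and (R2) hold with polynomial test functions, with ∮ the sum of the finite residues, and with
$$g^Y_{ij}(u,v)=\frac{u-v-b_{ij}/2}{u-v+b_{ij}/2}.$$
As in §2, the multiplicity of x is the rank of the local part of (3) at x.

Choose ħ so that $u\mapsto e^{\hbar u}$ is injective on $\operatorname{supp}(x)+\frac12\mathbb Z$. Put $q=e^{\hbar/2}$, and change variables by $\kappa_iz=e^{\hbar u}$ at node i. Choose a rational ℓ-weight for the quantum loop superalgebra with the same orders at the corresponding points.

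Let $S(t)=\sinh(\hbar t/2)/t$ and $\rho_{ij}(u,v)=S(u-v-b_{ij}/2)$. These functions are units at the points in question, and
$$g_{ij}/g_{ij}^Y=\rho_{ij}(u,v)/\rho_{ji}(v,u).$$
In the σ-term of (3), the product of these ratios is
$$\prod_{k<l}\rho_{i_ki_l}(u_k,u_l)\Big/\prod_{t<t'}\rho_{j_{t'}j_t}(u_{\sigma(t')},u_{\sigma(t)}).$$
Absorb the numerator into χ, together with the Jacobian and the ratios of the highest ℓ-weights. Absorb the denominator into φ. Both operations are invertible on jets and independent of σ. So the two local pairings have the same rank, and the Theorem applies. ∎

This comparison also shows that the ordinary multiplicities may be computed at a generic value of q.

**A finite formula in type A.** Here H is empty and $L(\psi')=S_s(W_0)$. Expand W₀ in products of decreasing segments:
$$[W_0]=\sum_{\mathfrak m}c_{\mathfrak m}\prod_{\Delta\in\mathfrak m}[\Delta].$$
The multisegment of W₀ has one segment $(\tau^{i-1}y,\dots,\tau y,y)$ for each point y of $B_i-\tau B_{i+1}$. The integers $c_{\mathfrak m}$ are the known signed sums of Kazhdan–Lusztig polynomials of symmetric groups, evaluated at 1 [Ze, CG]. By Lemma 4 and the multiplicativity of $\chi_s$, for x supported in Ω,
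$$\dim L(\psi)_x=\sum_{\mathfrak m}c_{\mathfrak m}\,T_s(\mathfrak m,C).$$
Here $T_s(\mathfrak m,C)$ counts the assignments of indices 1,…,n to the points of the segments of $\mathfrak m$ that satisfy three conditions:

* the indices weakly increase along each segment;
* only indices i with $s_i=-$ repeat within a segment;
* the points with index i form the multiset $C_i$.

This formula applies to every module V(P,f,c,Q) of [Z1, WZ].
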